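# Phase coexistence in the Ising model with short and long-range perturbations at all subcritical temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the first-order transition of the nearest-neighbor Ising model on $\mathbb Z^d$, $d\ge2$, under translation-invariant perturbations. At every temperature below the critical one we prove that two phases still coexist at a shifted value of the field, provided the perturbation has a small first moment. No symmetry or sign condition is imposed, and the moment condition is sharp for power-law potentials. For perturbations of finite range we obtain the Gibbs phase rule: there are exactly two ergodic phases on a $C^1$ hypersurface, and one off it. The proofs use a multiscale decomposition of the Ising states whose small parameter is controlled by the size of the coarse cells instead of the temperature.

## 1. Introduction

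The Ising model is used to describe magnets, alloys, adsorbed layers and fluids, although such systems always have further interactions, such as frustrating couplings, many-body forces or long-range tails. Its use rests on the Gibbs phase rule, according to which two phases coexist along a hypersurface in the space of interactions, [28]. A weak additional force should therefore displace the transition without removing it. As a mathematical statement the rule fails in the large spaces of interactions of the general theory, [9, 11, 29]; see also the discussion in [12]. For instance, an arbitrarily weak repulsion decaying as $|x|^{-\alpha}$ with $d<\alpha\le d+1$ destroys the spontaneous magnetization, [2].

Positive results for general perturbations have been confined to low temperatures. The Peierls argument handles pair perturbations with a small first moment, using the spin-flip symmetry, [14]. Without symmetry one has Pirogov–Sinai theory, [25, 31, 5], and its extension to sufficiently fast power-law decay, [24]. All of these are expansions around ground states. At intermediate temperatures long-range order is usually obtained from correlation inequalities, reflection positivity or exact solutions, and a general perturbation preserves none of them. To our knowledge it has remained open whether the Ising transition is stable all the way up to the critical temperature. We prove that it is.

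We first fix the setting. An *interaction* is a translation-invariant family $V=(V_X)$ of real functions of the spins $\sigma_x=\pm1$, $x\in X$, indexed by the finite nonempty sets $X\subset\mathbb Z^d$. We set
$$
\|V\|=\sum_{X\ni0}\frac{\mathcal L(X)}{|X|}\,\|V_X\|_\infty, \tag{1.1}
$$
where $\mathcal L(X)$ is the least cardinality of a nearest-neighbor connected set containing $X$. For a pair potential $J(x-y)\sigma_x\sigma_y$ this norm is comparable to $\sum_x|x||J(x)|$. We study the Gibbs measures with formal weight
$$
\exp\Big(\beta\sum_{\langle x,y\rangle}\sigma_x\sigma_y+h\sum_x\sigma_x+\sum_XV_X(\sigma)\Big). \tag{1.2}
$$
The field is itself an interaction, of norm $|h|$, and we write $V+h$ for the sum. Throughout, $d\ge2$ and $\beta>\beta_c(d)$ are fixed. We denote by $\mu^\pm$ the plus and minus states of the unperturbed model and by $m^*=\mu^+(\sigma_0)>0$ its spontaneous magnetization.

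**Definition 1.1.** A *state* is a translation-invariant Gibbs measure for (1.2). The *pressure*, relative to the Ising model, is the limit over cubes
$$
\psi(V)=\lim_{\Lambda\uparrow\mathbb Z^d}\frac1{|\Lambda|}\log\mu^s\Big(\exp\sum_{X\subset\Lambda}V_X\Big),\qquad s=\pm .
$$

We use the following standard facts, [13]. The pressure is independent of $s$, convex and $1$-Lipschitz. Its subgradients at $V$ are the functionals $W\mapsto\mu(e_W)$, where $\mu$ is a state for $V$ and $e_W=\sum_{X\ni0}W_X/|X|$. The ergodic components of a state are states, and limits of states along a convergent sequence of interactions are states.

Our combination of coarse cells with a cluster expansion is in the spirit of Katsoulakis, Plecháč, Rey-Bellet and Tsagkarogiannis, [17]. They decompose the Gibbs state of the short-range interaction into coarse variables and locally dependent fine variables, and take this decomposition as the reference for a cluster expansion that incorporates the remaining interaction. They also use it to reconstruct microscopic configurations region by region. For $d\ge2$ their factorization condition is known in the one-phase region. Coarse-graining in the coexistence region raises two difficulties:

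(a) the decomposition must remember the phase, which is not a local quantity;

(b) the perturbation changes the free energy of a droplet in proportion to its volume, whereas the cost of the droplet is proportional to its surface.

For (a) we take the phase of each cell as the coarse variable, and an independent field as the fine variables. This step adapts known tools: Pisztora's coarse-graining, [26, 3], the mixing estimate of [10], the relaxation argument of [19, 16], and the space-time coarse-graining of Glauber dynamics used by Ott, [22, 23]. The papers [23, 8] are the closest to ours. They prove analyticity in the temperature within the Ising model for $\beta>\beta_c$, where (b) does not arise. Even, finite-range perturbations of the planar model are treated at the critical point in [15, 21].

For (b) we need to bound the free energy of a region of arbitrary shape by its bulk value plus a small surface term. We obtain the bound by reconstructing a trial state from randomly translated copies of the region. The copies are arranged as in Matheron's dead leaves model, see [4], and their entropy is estimated by Shearer's inequality, [6]. The transition then follows from a forbidden-gap argument in the spirit of [20]. This part uses no expansion, which is why the norm (1.1) suffices. For finite-range perturbations we add a cluster expansion and count the phases.

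Several questions are not addressed here. We do not count the phases for perturbations of infinite range, we do not discuss Gibbs measures that lack translation invariance, and we do not quantify the admissible size of $V$ as $\beta\downarrow\beta_c$.

Section 2 introduces the coarse cells and the facts we need about the unperturbed model. Section 3 contains the decomposition and the main results, Section 4 gives examples, and Section 5 contains the proofs.

## 2. Coarse cells and the microscopic bond model

### 2.1. The coarse lattice

For an integer $L$ and $i\in\mathbb Z^d$ let $C_i=Li+\{0,\dots,L-1\}^d$, and put $C(A)=\bigcup_{i\in A}C_i$. We speak of *sites* of the coarse lattice and *points* of the microscopic one. The *first point* of a finite set is its least point in lexicographic order.

Sites are *adjacent* if their sup-distance is one, and connectedness of sets of sites refers to this relation. We write $A^{(r)}$ for the set of sites within distance $r$ of $A$, and we put $\partial A=A^{(1)}\setminus A$ and $\hat C_i=C(i^{(1)})$. The *holes* of a finite set $A$ are the finite components of its complement. Its *fill* $\bar A$ is the union of $A$ and its holes. Unless stated otherwise, $C$ denotes constants that depend only on $d$. We use three geometric facts.

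**(G1)** If $A$ is finite and connected and $H$ is a component of its complement, then $\partial A\cap H$ is connected, [30].

**(G2)** Consider mutually non-adjacent fills of finite connected sets, and a ray in direction $e_1$ that starts outside them. By (G1), the ray can be diverted along the boundary $\partial F$ of each fill $F$ that it meets. This gives a path that avoids all the fills.

**(G3)** The number of sets of $n$ sites, every component of which meets a given set of $k$ sites, is at most $C^{n+k}$. The same holds in dimension $d+1$.

### 2.2. The random-cluster representation

Let $\phi$ be the wired random-cluster measure on $\mathbb Z^d$ with cluster weight $2$ and edge parameter $p=1-e^{-2\beta}$. Coloring the finite clusters with independent uniform signs, and the infinite cluster with $s$, produces $\mu^s$.

**Definition 2.1.** A site $i$ is *regular* for a bond configuration $\omega$ if $C_i$ contains an open path of diameter at least $L/2$, and the restriction of $\omega$ to $\hat C_i$ has exactly one cluster $k_i$ of diameter at least $L/2$. The cluster $K_i$ of $\omega$ that contains $k_i$ is the *main cluster* of $i$.

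If $i$ and $j$ are adjacent and regular, then $k_i$ and $k_j$ intersect, so $K_i=K_j$. If $i$ is regular, each point of $C_i$ lies either in $k_i$ or in a cluster of $\omega$ of diameter less than $L/2$.

For $\beta>\beta_c$ there are constants $c_1,c_2>0$, depending on $\beta$ and $d$, such that
$$
\phi(i\text{ is not regular})\le c_1e^{-c_2L}, \tag{2.1}
$$
$$
\phi^1_r(e\text{ is open})-\phi^0_r(e\text{ is open})\le c_1e^{-c_2r}. \tag{2.2}
$$
Here $\phi^1_r$ and $\phi^0_r$ are the wired and free measures in the box of radius $r$ around an endpoint of the edge $e$. For $d\ge3$, (2.1) follows from [26] together with [3], and (2.2) is proved in [10]. For $d=2$ both follow from duality and exponential decay in the dual model, see [7, 1].

## 3. Multiscale decomposition and main results

### 3.1. Decomposition of the Ising states

We realize $\mu^\pm$ as functions of an i.i.d. field $U=(U_i)$ on the coarse lattice, with law $\mathbb P$. The variable $U_i$ includes independent uniform signs $\xi_x$, $x\in C_i$. From $U$ we shall construct, covariantly under translations:

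- a bond configuration $\omega$ with law $\phi$, independent of $\xi$;
- a set of exceptional sites, called *roots*;
- for each root $i$, a finite connected set $D_i\supset i^{(5)}$ that is a union of balls $j^{(5)}$.

The *default color* of a finite cluster is the value of $\xi$ at its first point. Let $\sigma^s$ be the spin configuration with default colors on the finite clusters and color $s$ on the infinite one. Its law is $\mu^s$.

**Definition 3.1.** The *contours* are the components of $\mathcal D=\bigcup_iD_i$. A finite connected set $F$ is *closed* if $\partial F$ contains no root and $D_i\subset F$ for every root $i\in F$.

Finite contours and their fills are closed. We say that $U_A=(U_i)_{i\in A}$ *determines* an object if any two realizations, in a fixed set of full measure, that agree on $A$ give the same object.

**Proposition 3.2.** *Let $\eta,\tau>0$. For all large $L$ the construction can be made so that the following hold.*

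*(a) Whether $i$ is a root is determined by $U_{i^{(2)}}$. If $i$ is not a root, it is regular, and $U_{i^{(2)}}$ determines $K_i\cap C_i$ and the default colors on $C_i\setminus K_i$. With these colors, and color $s$ on $K_i$, the mean spin in $C_i$ is within $\eta$ of $sm^*$.*

*(b) Whether $F$ is closed is determined by $U_{F^{(3)}}$. If it is, the sites of $\partial\bar F$ have a common main cluster $K_F$. Every other cluster meeting $C(F^{(1)})$ is finite and is not the main cluster of any site outside $\bar F$. Moreover, $U_{F^{(3)}}$ determines the sets $D_i$ for the roots $i\in F$, the set $K_F\cap C(F^{(1)})$, and the default colors on $C(F^{(1)})\setminus K_F$.*

*(c) For every finite $S$, the probability that all sites of $S$ are roots is at most $e^{-\tau|S|}$. There is also an event $\mathcal B_S$ with $\mathbb P(\mathcal B_S)\le e^{-\tau|S|}$ that occurs whenever $S$ is a union of sets $D_i$. It depends only on $U_{S^\circ}$, where $S^\circ=\{j:j^{(3)}\subset S\}$.*

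We always take $\tau$ large. By (c) and (G3), the components of $\mathcal D^{(3)}$ are then finite almost surely.

The phase of a cell can be prescribed at a cost that does not depend on $L$. For a fixed finite set $J$, let $\sigma^{s,J}$ be obtained from $\sigma^s$ by giving color $s$ to $K_j$ for every regular $j\in J$. Given $\omega$, this amounts to conditioning at most $|J|$ independent signs. Hence
$$
\mathbb E f(\sigma^{s,J})\le2^{|J|}\mu^s(f)\qquad\text{for all }f\ge0. \tag{3.1}
$$

### 3.2. Stability of the transition

**Theorem 3.3.** *Let $d\ge2$, $\beta>\beta_c(d)$ and $0<m<m^*$. There are $\varepsilon>0$ and a function $h_*$ on $\{\|V\|<\varepsilon\}$ with the following properties.*

1. *At $h=h_*(V)$ the model (1.2) has a state with magnetization at least $m$ and a state with magnetization at most $-m$.*
2. *For $h>h_*(V)$ every state has magnetization at least $m$. For $h<h_*(V)$ every state has magnetization at most $-m$.*
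3. *$|h_*(V)-h_*(V')|\le\|V-V'\|/m$, and $h_*(V)=0$ if $V$ is invariant under the spin flip.*

Let $\mathcal V_R$ be the finite-dimensional space of interactions of range at most $R$.

**Theorem 3.4.** *Let $d\ge2$, $\beta>\beta_c(d)$ and $R\ge1$. For $(V,h)$ in a neighborhood of the origin of $\mathcal V_R\times\mathbb R$, the model (1.2) has exactly one state if $h\ne h_*(V)$, and exactly two ergodic states $\mu_1,\mu_2$ if $h=h_*(V)$. Near the origin of $\mathcal V_R$ the function $h_*$ is $C^1$ and satisfies the Clausius–Clapeyron relation*
$$
Dh_*(V)W=-\frac{\mu_1(e_W)-\mu_2(e_W)}{\mu_1(\sigma_0)-\mu_2(\sigma_0)} . \tag{3.2}
$$

*Outline of the proof:* We remove the large contours from a big box. The threshold for being large depends on the configuration, and is chosen so that the positions of the large contours carry little entropy. What remains splits into a plus region and a minus region. The contribution of each region is at most the pressure times its volume, up to a surface term whose coefficient does not depend on $L$. The cost $\tau$ of the contours exceeds this coefficient, so a fine mixture of the two phases is improbable. The magnetization must therefore jump as $h$ varies. For Theorem 3.4 we use the independence of $U$ to write the partition function exactly as a Pirogov–Sinai model with signed weights.

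## 4. Examples

### 4.1. Competing short and long-range interactions

Let $V_{\{x,y\}}=-g|x-y|^{-\alpha}\sigma_x\sigma_y$ with $g>0$ and $\alpha>d$. The norm (1.1) is finite exactly when $\alpha>d+1$. In that case Theorem 3.3 gives a positive spontaneous magnetization for small $g$. For $\alpha\le d+1$ the spontaneous magnetization vanishes for every $g>0$, [2].

Thus, at every $\beta>\beta_c$, ferromagnetism survives a sufficiently weak repulsion if and only if $\alpha>d+1$. The case $\alpha=d+1$ also shows that $\mathcal L(X)$ in (1.1) cannot be replaced by $\mathcal L(X)^\theta$ for any $\theta<1$.

### 4.2. A lattice gas with three-body forces

Add $g\sum_x\sigma_x\sigma_{x+e_1}\sigma_{x+e_2}$ to the Ising exponent. This term breaks the particle–hole symmetry. For small $g$ of either sign, Theorem 3.4 gives exactly two ergodic phases at the field
$$
h_*=-g\,\mu^+(\sigma_0\sigma_{e_1}\sigma_{e_2})/m^*+o(g).
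$$
By Theorem 3.3, coexistence persists when a weak pair potential of any sign with decay exponent $\alpha>d+1$ is added as well.

**Remark 4.1.** A small change of $\beta$ is itself a small perturbation. By compactness, the admissible size of $V$ for coexistence can be chosen uniformly on each compact subinterval of $(\beta_c,\infty)$.

## 5. Proofs

### 5.1. Construction of the decomposition

We first show that a layer of regular cells makes connectivity a local question.

**Lemma 5.1.** *Let $A$ be finite and connected, and suppose that all sites of $\partial A$ are regular. If two points of $C(A^{(1)})$ are connected, they are connected by open edges of the boxes $\hat C_j$, $j\in A^{(1)}$.*

*Proof.* This is clear if their cluster has diameter less than $L/2$. Otherwise every point of the cluster in a cell $C_j$, $j\in\partial A$, belongs to $k_j$. Take an open path between the two points. Each maximal part of it outside $C(A)$ lies in $C(H)$ for one component $H$ of the complement of $A$, and it begins and ends in $C(\partial A\cap H)$. By (G1) it can be replaced by a path in the union of the $k_j$, $j\in\partial A\cap H$. $\square$

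Attach to each edge a rate-one Poisson clock on $(-\infty,0]$, with independent uniform marks in $[0,1]$. Let $U_i$ consist of the signs in $C_i$ and the marked clocks of the edges whose first point lies in $C_i$.

When the clock of $e$ rings with mark $u$, the edge is updated. If its endpoints are connected without using $e$, it is set open exactly when $u\le p$. Otherwise it is set open exactly when $u\le p/(2-p)$. In a finite box, the *upper chain* has wired boundary conditions and starts with all edges open. The *lower chain* has free boundary conditions and starts with all edges closed. The updates are monotone, so any chain run in a larger box from an earlier time lies between these two.

Let $\omega_t$ be the decreasing limit of the upper chains at time $t$, as the box and the running time increase to infinity. It has law $\phi$. We set $\omega=\omega_0$.

The next argument is that of [19]; see [16] for the random-cluster model.

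**Lemma 5.2.** *Let $a(n)$ be the probability that the upper and lower chains in the box of radius $n$ around $e$ disagree at $e$ after running for time $n$. Then $a(n)=O(n^{-k})$ for every $k$.*

*Proof.* Constants in this proof may depend on $\beta$. The sequence $a(n)$ is nonincreasing. It tends to zero by (2.2) and the convergence of each chain in a fixed box.

Run the two chains in the box of radius $2n$ for time $2n$, and let $r\le n$. At half time they disagree somewhere in the box of radius $r$ with probability at most $Cr^da(n)$. Given this, they disagree at $e$ at the end with probability at most $a(n)$.

Suppose instead that they agree on the small box at half time. Consider the stationary wired and free chains of the small box, driven by the same clocks. The stationary wired chain dominates our lower chain, and the stationary free chain is dominated by our upper chain. Hence at half time both of our chains lie between the stationary ones on the small box, and this order persists. By (2.2),
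$$
a(2n)\le Cr^da(n)^2+c_1e^{-c_2r}.
$$
The choice $r=\min(n,\lfloor a(n)^{-1/(2d)}\rfloor)$ gives $a(2n)\le Ca(n)^{3/2}+c_1e^{-c_2n}$. Since $a(n)\to0$, the claim follows. $\square$

*Proof of Proposition 3.2.*

*Step 1: good blocks.* For $n\ge0$ let $I_n=[-(n+1)L,-nL]$. Run the upper and lower chains in $C(i^{(2)})$ from time $-(n+2)L$. Call the block $(i,n)$ *good* if, throughout $I_n$, the two chains agree on $\hat C_i$ and $i$ is regular for their common configuration. For $n=0$ we also require that the bound on the mean spin in (a) hold at time $0$ for both values of $s$.

At a fixed time in $I_n$, agreement or regularity fails with probability at most $CL^da(L-1)+c_1e^{-c_2L}$, because $\omega_t$ lies between the chains. Each value taken by the pair of chains during $I_n$ is taken just before a ring or at the end of $I_n$. Taking the expectation of the number of such failures costs a factor $CL^{d+1}$, so the resulting bound still tends to zero.

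With probability tending to one, the infinite cluster meets $C_i$ and equals $K_i$. The additional requirement for $n=0$ therefore also holds with probability tending to one, by the ergodic theorem for $\mu^\pm$. Thus each block is bad with probability at most $q_L$, where $q_L\to0$.

Blocks at mutual sup-distance at least $5$ are independent. Hence any $k$ given blocks are all bad with probability at most $q_L^{k/5^{d+1}}$. In particular the components of bad blocks are finite for large $L$.

Call $i$ a root if $(i,0)$ is bad. Let $\mathcal C_i$ be the component of bad blocks containing $(i,0)$, and let $\pi$ be the projection onto space. We define $D_i=(\pi\mathcal C_i)^{(5)}$. Part (a) and the first claim in (c) follow.

Let $\mathcal B_S$ be the event that there is a finite set $\mathcal C$ of bad blocks, each component of which reaches level $0$, with $(\pi\mathcal C)^{(5)}=S$. This event depends only on $U_{S^\circ}$. By (G3), for large $L$,
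$$
\mathbb P(\mathcal B_S)\le\sum_{k\ge|S|/11^d}C^{k+|S|}q_L^{k/5^{d+1}}\le e^{-\tau|S|}.
$$
This proves (c).

*Step 2: the bonds at a root.* Let $\mathcal C=\mathcal C_i$, and suppose that $U'=U$ on $(\pi\mathcal C)^{(3)}$. Then $\mathcal C$ is also a component of bad blocks for $U'$. Compare the upper chains driven by $U$ and $U'$ in the same very large box, started at the same very early time. We represent the wired boundary condition by opening all edges outside the box.

We claim that the two chains agree on $\hat C_j$ during $I_n$ for every block $(j,n)$ in or adjacent to $\mathcal C$. For the good blocks this follows from monotonicity. For the others we argue forward in time.

Let $A$ be a component of $\{j:(j,n)\in\mathcal C\}$. Agreement holds on $\hat C_j$, $j\in A$, at the start of $I_n$, by the claim for $(j,n+1)$. The blocks $(j,n)$ with $j\in\partial A$ are good. We therefore only need to consider the update of an edge $e$ that has both endpoints in $C(A)$ and belongs to no $\hat C_j$, $j\in\partial A$. Closing $e$ does not affect the regularity of $\partial A$. By Lemma 5.1, whether its endpoints are connected without $e$ is decided by edges on which the chains agree. The update is thus the same in both chains, which proves the claim.

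Passing to the limit, $\omega(U)=\omega(U')$ on $\hat C_i$.

*Step 3: closed sets.* By (a) and Step 2, $U_{F^{(3)}}$ determines whether $F$ is closed. If it is, $U_{F^{(3)}}$ also determines the sets $D_i$ of its roots and the restriction of $\omega$ to each $\hat C_j$, $j\in F^{(1)}$. The cluster $K_F$ is well defined by (G1). By Lemma 5.1, the partition of $C(F^{(1)})$ into clusters is determined.

Consider a cluster other than $K_F$ that meets $C(F^{(1)})$. If its diameter is less than $L/2$, all claims are clear. Otherwise it avoids $C(\partial\bar F)$, so it lies in $C(\bar F)$. It is then finite and is not the main cluster of a site outside $\bar F$.

It remains to show that the first point of such a cluster lies in $C(F^{(1)})$. Suppose that it lies in $C_j$, where $j$ belongs to a hole $H$ of $F$ and $j\notin\partial F$. The cluster then meets $C(\partial F\cap H)$, so it contains $k_l$ for every $l\in\partial F\cap H$. One such $l$ has a smaller first coordinate than $j$, and $k_l$ meets $C_l$. This contradicts the definition of the first point, and (b) follows. $\square$

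### 5.2. Large contours and reconstruction

In this subsection we prove Theorem 3.3. Put $\eta=(m^*-m)/9$. We choose $\tau$ large, depending only on $d$ and $\eta$, and then take $L$ from Proposition 3.2. For the moment the field is included in $V$, and we assume
$$
\lambda:=L^d\|V\|\le\eta .
$$

For a finite set $A$ of sites write
$$
V_A=\sum_{X\subset C(A)}V_X,\qquad w(A)=\sum_{X\subset C(A)}\|V_X\|_\infty,\qquad \bar w=L^d\sum_{X\ni0}\frac{\|V_X\|_\infty}{|X|},
$$
and let $\psi_L=L^d\psi(V)$. Then $|\psi_L|\le\lambda$, $\bar w\le\lambda$, and
$$
0\le\bar w|A|-w(A)\le C\lambda|\partial A|. \tag{5.1}
$$
Indeed, the difference is at most the sum of $\|V_X\|_\infty$ over the sets $X$ that meet both $C(A)$ and its complement. A tree spanning such a set must use an edge leaving $C(A)$. So a given $X$ has at most $C\mathcal L(X)L^{d-1}|\partial A|$ translates of this kind.

Let $\Lambda$ be a cube of $N$ sites, and let $\mathbb Q_\Lambda$ be the probability measure proportional to $e^{V_\Lambda(\sigma^+)}\mathbb P$. Its normalization is $e^{\psi_LN+o(N)}$. All terms $o(N)$ below are uniform in the configuration.

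*Step 1: large contours and labels.* Let $N_v$ be the number of contours that meet $\Lambda$ and whose fill has $v$ sites. Define
$$
t=\min\big(\{v:N_v>\eta Nv^{-4}\}\cup\{N\}\big).
$$
A contour anywhere in $\mathbb Z^d$ is *large* if its fill has at least $t$ sites, and *small* otherwise. Let $S$ be the union of the large contours that meet $\Lambda$.

The maximal fills of small contours are called *islands*. The sites lying in no island and no large contour form the *sea*. An island $F$ is closed and contains no large contour, and $\partial F$ lies in the sea. Since $t\le N$, an island that meets $\Lambda$ is the fill of a contour that meets $\Lambda$. Therefore
$$
\sum_{\text{islands }F\text{ meeting }\Lambda}|F|^2\le\eta N\sum_vv^{-2}\le2\eta N. \tag{5.2}
$$
Islands with more than $k$ sites thus cover at most $2\eta N/k$ sites of $\Lambda$. It follows that the islands meeting both $\Lambda$ and its complement cover $o(N)$ sites.

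The *label* of a sea site $i$ is the color of $K_i$ in $\sigma^+$. The label of a site in an island $F$ is the color of $K_F$. Let $A_s$ be the set of sites of $\Lambda\setminus S$ with label $s$. Adjacent labelled sites have equal labels, so
$$
|\partial A_s|\le|S|+|\partial\Lambda|. \tag{5.3}
$$

In fact, labelled sites at distance at most $6$ have equal labels. If a path of at most six steps between them crosses a large contour, it enters and leaves through sea sites. Every intermediate site is within distance $5$ of the sea and hence is not a root. The two sea sites therefore have the same main cluster. Consequently $A_+^{(3)}$, $A_-^{(3)}$ and $S^\circ$ are pairwise disjoint.

**Lemma 5.3.** *The number of possible triples $(S,A_+,A_-)$ with $|S|=n\ge1$ is at most $(C/\eta)^n$.*

*Proof.* Suppose $S$ consists of $k$ contours. The definition of $t$ gives $k\ge\eta Nt^{-4}$. Every contour satisfies $|\bar\Gamma|\le|\Gamma|^d$, so $t\le(n/k)^d$. Hence
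$$
\binom Nk\le(e/\eta)^k(n/k)^{4dk}\le(C/\eta)^n .
$$
Choose one site of $\Lambda$ in each contour, apply (G3), and sum over $k\le n$. Finally, $\Lambda\setminus S$ has at most $3^dn$ components, and the label is constant on each. $\square$

*Step 2: splitting the entropy.* Fix a triple for which the event $\mathcal E$ that it occurs has positive probability. Let $\nu=\mathbb Q_\Lambda(\cdot\mid\mathcal E)$. Write $\mathcal R(B)$ for the relative entropy of the law of $U_B$ under $\nu$ with respect to its law under $\mathbb P$. Then
$$
\log\mathbb E[e^{V_\Lambda};\mathcal E]=\nu(V_\Lambda)-\mathcal R(\mathbb Z^d).
$$

Order a finite set $B$, and let $r_i\ge0$ be the conditional relative entropy of $U_i$ given its predecessors in $B$. Since $\mathbb P$ is a product measure, the chain rule and convexity give
$$
\mathcal R(B)=\sum_{i\in B}r_i,\qquad\mathcal R(B')\le\sum_{i\in B'}r_i\quad\text{for }B'\subset B. \tag{5.4}
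$$
In particular, $\mathcal R$ is superadditive on disjoint sets. Since $\nu(\mathcal B_S)=1$, we also have $\mathcal R(S^\circ)\ge\tau|S|$. Together with (5.1) and (5.3) this yields
$$
\log\mathbb E[e^{V_\Lambda};\mathcal E]\le\sum_{s=\pm}\big(\nu(V_{A_s})-\mathcal R(A_s^{(3)})\big)-(\tau-C)|S|+o(N). \tag{5.5}
$$

*Step 3: reconstruction of a trial state.* The next lemma is the main estimate. Its constant does not depend on $L$ or on the shape of the region.

**Lemma 5.4.** *Let $A=A_s$ be nonempty and put $B=A^{(3)}$. Then*
$$
\nu(V_A)-\mathcal R(B)\le\psi_L|A|+C\Big(1+\frac{\lambda N}{|A|}\Big)|\partial A|+o(N).
$$

*Proof.* Let $\Lambda'$ be another cube, which will tend to infinity with $\Lambda$ fixed. Choose $z_1,z_2,\dots$ independently and uniformly in the difference set $\Lambda'-B$, whose cardinality is $M\sim|\Lambda'|$. The *pieces*
$$
\Pi_k=\big(\Lambda'\cap(B+z_k)\big)\setminus\bigcup_{l<k}(B+z_l)
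$$
partition $\Lambda'$ almost surely. If $\emptyset\ne T\subset B$ and $T+z\subset\Lambda'$, then exactly $|T-B|$ translates of $B$ meet $T+z$. Thus
$$
\sum_k\Pr(z_k=z,\ T+z\subset\Pi_k)=\frac1M\sum_{k\ge1}\Big(1-\frac{|T-B|}M\Big)^{k-1}=\frac1{|T-B|}. \tag{5.6}
$$

Take independent samples $U^1,U^2,\dots$ from $\nu$, independent of the $z_k$. Set $U'_i=U^k_{i-z_k}$ for $i\in\Pi_k$, and use fresh variables with law $\mathbb P$ outside $\Lambda'$.

*Entropy.* Given the translations, the relative entropy of $U'$ is $\sum_k\mathcal R(\Pi_k-z_k)$. It is finite, so Proposition 3.2 applies to $U'$. Given $z_k$, each site of $B$ lies in $\Pi_k-z_k$ with probability at most $(1-|B|/M)^{k-1}$. By (5.4), the mean relative entropy is at most
$$
M\,\mathcal R(B)/|B|. \tag{5.7}
$$

*Seams.* Let $\Sigma$ be the set of $j\in\Lambda'$ for which $j^{(6)}$ is not contained in a single piece. If $j^{(6)}\subset\Lambda'$, then by (5.6) the probability that $j\notin\Sigma$ is the number of translates of $B$ containing $j^{(6)}$ divided by the number meeting it. Both numbers are within $C|\partial A|$ of $|B|$. Hence the mean of $|\Sigma|$ is at most
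$$
C|\Lambda'|\,|\partial A|/|B|+o(|\Lambda'|). \tag{5.8}
$$
For fixed translations define $\Psi=\max_{J\subset\Sigma}V_{\Lambda'}(\sigma^{s,J})$. Summing (3.1) over $J$ gives
$$
\log\mathbb Ee^{\Psi}\le\log\mu^s(e^{V_{\Lambda'}})+|\Sigma|\log3. \tag{5.9}
$$

*Spins.* For a sample from $\nu$ and $i\in A$, let $T_i=i^{(3)}$ if $i$ is in the sea, and $T_i=F^{(3)}$ if $i$ is in the island $F$. We have $T_i\subset B$ unless the island of $i$ leaves $\Lambda$, and this happens for $o(N)$ sites.

To lighten the notation in this paragraph and the next two, identify the $k$th sample with its translate by $z_k$. Let $J$ consist of the sites $j\in\Sigma$ such that $j^{(2)}$ lies in one piece and $j$ is a sea site of the corresponding sample. We claim that if $i\in A$ and $T_i\subset\Pi_k$, then $\sigma^{s,J}(U')=\sigma^+(U^k)$ on $C_i$.

Start at $i$ if it is a sea site, and otherwise at a site of $\partial F$. By (G2), there is a path from this site through the sea of $U^k$ that is infinite or ends next to a large contour $\Gamma$. In the second case its last site is within distance $6$ of the center of a ball $l^{(5)}\subset\Gamma$, and $l\notin B$. In both cases there is a first site $j$ on the path with $j^{(6)}\not\subset\Pi_k$. Up to and including $j$, all sites of the path have their $2$-neighborhoods in $\Pi_k$. They are therefore regular for $\omega(U')$ and have a common main cluster, and $j\in J$.

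It follows that $K_i$, or $K_F$ in the case of an island, has color $s$ in $\sigma^{s,J}(U')$, as it does in the sample. The other clusters meeting $C_i$ are not recolored. For a sea site they have diameter less than $L/2$. For an island we use Proposition 3.2(b) and $J\cap F=\emptyset$. Their default colors are those of the sample, by (a) and (b). This proves the claim.

*Energy.* For $X\subset C(A)$, let $T_X$ be the union of the $T_i$ over the cells meeting $X$. Call the copy $X+Lz_k$ *intact* if $T_X+z_k\subset\Pi_k$, with $T_X$ computed from $U^k$. By the claim, an intact copy has the same energy as in its sample. Different intact copies are different subsets of $C(\Lambda')$. Put
$$
\delta_X=1-\mathbf 1_{\{T_X\subset B\}}\frac{|B|}{|T_X-B|}\in[0,1],\qquad\Delta=\sum_{X\subset C(A)}\|V_X\|_\infty\,\nu(\delta_X).
$$

Apply (5.6) and let $\Lambda'\uparrow\mathbb Z^d$. Per site of $\Lambda'$, the intact copies have mean energy at least $(\nu(V_A)-\Delta)/|B|$, and the sum of their sup-norms has mean $(w(A)-\Delta)/|B|$. The sup-norms of all terms add up to at most $\bar w$ per site. So the mean of $\Psi(U')/|\Lambda'|$ is asymptotically at least
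$$
\big(\nu(V_A)-2\Delta-\bar w|B|+w(A)\big)/|B|. \tag{5.10}
$$

For fixed translations, the mean of $\Psi(U')$ minus the relative entropy of $U'$ is at most $\log\mathbb Ee^\Psi$. Average this inequality over the translations and insert (5.7)–(5.10). Using (5.1) and $|B\setminus A|\le C|\partial A|$, we obtain
$$
\nu(V_A)-\mathcal R(B)\le\psi_L|A|+C|\partial A|+2\Delta .
$$

It remains to bound $\Delta$. For a connected set $T$ we have $|T-B|\le|B|+|T||\partial B|$, as one sees by adding the sites of $T$ one at a time. The set $T_X$ lies in a connected set of at most $\mathcal L(X)+\sum_{x\in X}|T_{i(x)}|$ sites, where $i(x)$ is the site whose cell contains $x$. Therefore
$$
\delta_X\le\sum_{x\in X}\mathbf 1_{\{T_{i(x)}\not\subset B\}}+\frac{C|\partial A|}{|A|}\Big(\mathcal L(X)+\sum_{x\in X}|T_{i(x)}|\Big).
$$
By (1.1), $\sum_{X\ni x}\|V_X\|_\infty\le\|V\|$ and $\sum_{X\subset C(A)}\mathcal L(X)\|V_X\|_\infty\le\lambda|A|$. By (5.2), $\sum_{i\in A}|T_i|\le CN$. Hence $\Delta\le C\lambda N|\partial A|/|A|+o(N)$. $\square$

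*Step 4: the gap in the magnetization.* Call a triple *mixed* if, for each $s$, either $|A_s|\ge\eta N$ or $|A_s|\le|S|$. For a mixed triple,
$$
\nu(V_{A_s})-\mathcal R(A_s^{(3)})\le\psi_L|A_s|+C|S|+o(N).
$$
In the first case this follows from Lemma 5.4, (5.3) and $\lambda\le\eta$. In the second it follows from $\nu(V_{A_s})\le\lambda|A_s|$ and $|\psi_L|\le\lambda$.

Now (5.5) gives $\mathbb Q_\Lambda(\mathcal E)\le e^{-(\tau-C)|S|+o(N)}$. For $\tau$ large in terms of $d$ and $\eta$, Lemma 5.3 implies that for every $\delta>0$
$$
\mathbb Q_\Lambda(\text{the triple is mixed and }|S|\ge\delta N)\le e^{-\delta N+o(N)}. \tag{5.11}
$$

Fix an integer $\ell$ and take $\delta=\eta\ell^{-d}$. Let $Y_\ell$ be the absolute value of the mean spin in a cube of $\ell^d$ cells, averaged over all such cubes in $\Lambda$.

By Proposition 3.2(a) and (5.2), the mean spins of the labelled cells of $\Lambda$ differ from $m^*$ times their labels by at most $5\eta N$ in total. Outside the event in (5.11) there are two possibilities.

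- We have $|S|<\delta N$. Then all but $\eta N$ of the cubes avoid $S$ and carry a single label.
- We have $|S|<|A_s|<\eta N$ for some $s$. Then all but $2\eta N$ sites of $\Lambda$ carry the label $-s$.

In both cases $Y_\ell\ge m^*-9\eta-o(1)=m-o(1)$.

Average the law of $\sigma^+$ under $\mathbb Q_\Lambda$ over the choice of origin in $C(\Lambda)$, and take a subsequential limit as $\Lambda\uparrow\mathbb Z^d$. The limit is a state for $V$. In this state the absolute mean spin of a cube of side $\ell L$ has expectation at least $m-C/\ell$, for every $\ell$. The ergodic theorem and the ergodic decomposition now give
$$
L^d\|V\|\le\eta\quad\Longrightarrow\quad\text{some state }\mu\text{ for }V\text{ has }|\mu(\sigma_0)|\ge m. \tag{5.12}
$$

*Step 5: conclusion.* We separate the field from $V$ again. Let $h_0=\eta/(2L^d)$ and $\varepsilon=m^*h_0/2$, and suppose $\|V\|<\varepsilon$. Let $H_\pm$ be the set of $h\in[-h_0,h_0]$ for which some state of $V+h$ satisfies $\pm\mu(\sigma_0)\ge m$. These two sets are closed, and by (5.12) they cover the interval.

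Every state at $h_0$ satisfies
$$
h_0\,\mu(\sigma_0)\ge\psi(V+h_0)-\psi(V)\ge m^*h_0-2\|V\|>0.
$$
Hence $h_0\in H_+$, and likewise $-h_0\in H_-$. The two sets therefore have a common point $h_*(V)$, which proves assertion 1.

Assertion 2 follows from the convexity of $\psi$ in $h$. It shows that $h_*(V)$ is unique, so $h_*(V)=0$ when $V$ is invariant under the spin flip.

Finally, suppose $h=h_*(V)\ge h'=h_*(V')$. Choose a state $\mu$ for $V+h$ with magnetization at most $-m$, and a state $\mu'$ for $V'+h'$ with magnetization at least $m$. Monotonicity of subgradients gives
$$
0\le(\mu-\mu')\big(e_{V-V'}+(h-h')\sigma_0\big)\le2\|V-V'\|-2m(h-h').
$$
This completes the proof of Theorem 3.3. $\square$

### 5.3. Cluster expansion and the number of phases

A *polymer* is a finite connected set $\gamma$ of sites, together with a sign on each component of its complement. Let $\rho(\gamma)$ be translation-invariant real weights. For a finite set $A$ without holes, put
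$$
Z^s(A)=\sum\prod_\gamma\rho(\gamma). \tag{5.13}
$$
The sum runs over families of disjoint, non-adjacent polymers with $\gamma^{(1)}\subset A$, whose signs match and whose outermost sign is $s$. We use the basic stability estimate of Pirogov–Sinai theory, which is due to [31] and is proved for weights of arbitrary sign in [5].

**Theorem 5.5** ([31, 5]). *There are constants $\tau_0$ and $C_0$, depending only on $d$, with the following property. If $|\rho(\gamma)|\le e^{-\tau_0|\gamma|}$ for all $\gamma$, then there are $f\in[-1,1]$ and a sign $s$ such that, for all finite $A$ without holes,*
$$
|Z^\pm(A)|\le e^{f|A|+C_0|\partial A|},\qquad|Z^s(A)|\ge e^{f|A|-C_0|\partial A|}.
$$

*Proof of Theorem 3.4.* Fix $\eta=1$, take $\tau$ large depending on $d$, and choose $L$ from Proposition 3.2.

For an interaction $V$ of finite range, with the field included, let $V_{i,k}$ be the sum of the $V_X$ such that the first point of $X$ lies in $C_i$ and $k\ge1$ is minimal with $X\subset C(i^{(k)})$. Let $\mathcal O$ be the set of finite-range interactions satisfying
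$$
\|V_{i,k}\|_\infty<\exp(-\tau|i^{(k+2)}|)\qquad\text{for all }k\ge1.
$$
For every $R'$, the set $\mathcal O\cap\mathcal V_{R'}$ is an open neighborhood of the origin in $\mathcal V_{R'}$. Assume from now on that $V\in\mathcal O$.

*Step 1: reconstruction from the contours.* For a finite connected set $\Gamma$, let $\mathcal A_\Gamma$ be the event that $\Gamma$ is closed and equals the union of the sets $D_i$ of its roots. Let $\mathcal G$ be a finite family of disjoint, non-adjacent sets $\Gamma$ for which these events occur. We define spins $\sigma^{\mathcal G,s}$ from the outside inwards, starting with the label $s$.

If the label outside $\Gamma\in\mathcal G$ is $s'$, give $K_\Gamma$ the color $s'$ and use default colors on the rest of $C(\Gamma^{(1)})$. This defines the spins in $C(\Gamma)$. It also assigns a label to each hole $H$, namely the color of the main cluster of $\partial\Gamma\cap H$. By Proposition 3.2(b), both depend only on $s'$ and $U_{\Gamma^{(3)}}$.

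A site $j$ outside all members of $\mathcal G$ takes the label of the smallest hole containing it, or $s$ if there is none. If $j$ is not a root, its spins are defined from this label by Proposition 3.2(a). If it is a root, we set them equal to $+1$.

We shall use the following consistency property. Suppose a finite set $A$ contains the fills of the members of $\mathcal G$, and every root in $A$ belongs to a member. Suppose also that the sites of $A$ adjacent to its complement form a connected layer that meets no member. Then on $C(A)$, the configuration $\sigma^{\mathcal G,s}$ is obtained by giving color $s$ to the main cluster of this layer and default colors to all other clusters. This follows by induction from the outside, using Proposition 3.2(b). Indeed, by (G2), each site of $A$ outside the members is joined through non-roots to the boundary layer of the smallest hole containing it, or to that of $A$.

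*Step 2: the polymer model.* Assign the *support* $\Gamma^{(3)}$ to a set $\Gamma$, the support $i^{(2)}$ to a site $i$, and the support $i^{(k+2)}$ to a pair $(i,k)$. Call such an object *allowed* in $A$ if the $1$-neighborhood of its support lies in $A$. With all objects restricted to be allowed, define
$$
Z^s(A)=\sum_{\mathcal G}\mathbb E\Big[\prod_{\Gamma\in\mathcal G}\mathbf 1_{\mathcal A_\Gamma}\prod_{i\notin\bigcup\mathcal G}\mathbf 1_{\{i\text{ is not a root}\}}\prod_{(i,k)}e^{V_{i,k}(\sigma^{\mathcal G,s})}\Big]. \tag{5.14}
$$
For each $U$ at most one family contributes, since its union must be the union of the $D_i$ over the allowed roots. The empty family contributes with positive probability, by the Lovász local lemma. Thus $Z^s(A)>0$, and $\log Z^s(A)$ is convex in $V$, with gradient $O(|A|)$ in each space $\mathcal V_{R'}$.

Write the second and third kinds of factors as $1-\mathbf 1_{\{i\text{ is a root}\}}$ and $1+(e^{V_{i,k}}-1)$, and expand. In each term, split the union of the supports into components $\gamma$. Given the label outside $\gamma$, the factors belonging to $\gamma$ and the labels just inside its holes depend only on $U_\gamma$. Summing over these labels and using independence, we find that (5.14) has the form (5.13).

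Consider a term of $\rho(\gamma)$, with $G=\bigcup\mathcal G$, a set $I$ of prescribed roots, and a set $\mathcal M$ of pairs. By Proposition 3.2(c), its absolute value is at most
$$
e^{-\tau(|G|+|I|)/2}\prod_{(i,k)\in\mathcal M}2e^{-\tau|i^{(k+2)}|}.
$$
The supports cover $\gamma$, and there are at most $4^{|\gamma|}$ choices of $G$ and $I$. Summing also over $\mathcal M$ gives
$$
|\rho(\gamma)|\le8^{|\gamma|}\exp\big(-\tau|\gamma|/(2\cdot7^d)\big). \tag{5.15}
$$
Hence Theorem 5.5 applies. The bound also holds for complex $V$ satisfying the inequalities that define $\mathcal O$. By Cauchy's estimate it holds for the gradient of $\rho(\gamma)$ as well, up to a factor that is locally bounded on $\mathcal O\cap\mathcal V_{R'}$.

*Step 3: identification of the pressure.* Let $\Lambda$ be a large cube. Apply the consistency property to $\{j:j^{(3)}\subset\Lambda\}$, and use (3.1) with $J$ a single site of the boundary layer of this set. This gives
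$$
Z^\pm(\Lambda)\le\exp\big(\psi_L|\Lambda|+o(|\Lambda|)\big), \tag{5.16}
$$
and therefore $f\le\psi_L$.

For the converse, let $Y$ be the component of $\partial\Lambda\cup\mathcal D^{(3)}$ containing $\partial\Lambda$. It has the form $\partial\Lambda\cup S^{(3)}$, where $S$ is a finite union of contours. Each component $A$ of $\Lambda\setminus Y$ is a hole of $Y$, and the contours in $A$ are allowed in $A$. By (G1) the consistency property applies to $A$. So the true spins in $C(A)$ are those of (5.14) for one of the two signs.

The integrands of (5.14) for different $A$ are independent of each other and of $\mathcal B_S$. The terms $V_{i,k}$, $i\in\Lambda$, that are allowed in no $A$ contribute at most $C|Y|$. Consequently,
$$
\mu^+(e^{V_\Lambda})\le e^{O(|\partial\Lambda|)}\sum_Se^{-\tau|S|+C|Y|}\prod_A\big(Z^+(A)+Z^-(A)\big)\le e^{f|\Lambda|+O(|\partial\Lambda|)}.
$$
In the last step we used Theorem 5.5, the bound $|Y|\le|\partial\Lambda|+7^d|S|$, and the fact that there are at most $C^{n+|\partial\Lambda|}$ sets $S$ of size $n$. Hence $f=\psi_L$.

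*Step 4: the subgradients.* Let $\mathcal S^s$ be the set of $V\in\mathcal O$ such that
$$
Z^{-s}(A)\le e^{2C_0|\partial A|}Z^s(A)\qquad\text{for all finite }A\text{ without holes}.
$$
By Theorem 5.5, $\mathcal S^+$ and $\mathcal S^-$ cover $\mathcal O$. They are relatively closed in each $\mathcal O\cap\mathcal V_{R'}$. On $\mathcal S^s$ we have $|\Lambda|^{-1}\log Z^s(\Lambda)\to\psi_L$, by Step 3.

For a polymer with outer sign $s$, and sign $s(H)$ on each hole $H$, set
$$
\zeta(\gamma)=\rho(\gamma)\prod_H\frac{Z^{s(H)}(H)}{Z^s(H)}.
$$
Iterating the sum over outermost polymers expresses $Z^s(\Lambda)$ as a gas of such polymers with activities $\zeta$, subject only to being disjoint and non-adjacent.

Fix $R'$. On $\mathcal S^s\cap\mathcal V_{R'}$, the product over holes is at most $e^{C|\gamma|}$, and its logarithmic gradient is $O(|\gamma|^d)$. By (5.15) and [18], the cluster expansions of $\log Z^s(\Lambda)$ and of its gradient converge, locally uniformly on this set. Thus
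$$
g^s(V)=\lim_{\Lambda\uparrow\mathbb Z^d}\frac{\nabla\log Z^s(\Lambda)}{L^d|\Lambda|}
$$
exists and is continuous on $\mathcal S^s\cap\mathcal V_{R'}$. By (5.16) and the convexity of $\log Z^s$, it is a subgradient of the restriction of $\psi$ to $\mathcal V_{R'}$.

The subdifferential of a finite convex function in finite dimension is the convex hull of the limits of its gradients, [27, Theorem 25.6]. Hence the subdifferential of this restriction at $V$ equals
$$
\operatorname{conv}\{g^s(V):\ s\text{ such that }V\in\mathcal S^s\}. \tag{5.17}
$$

*Step 5: conclusion.* Formula (5.17) holds for arbitrarily large $R'$, and the functionals $\mu\mapsto\mu(e_W)$, with $W$ of finite range, separate states. Distinct ergodic states are affinely independent. So every $V\in\mathcal O$ has at most two ergodic states, and only one unless $V\in\mathcal S^+\cap\mathcal S^-$.

The origin lies in both sets, and the magnetizations of its states fill $[-m^*,m^*]$. By (5.17), the components of $g^+(0)$ and $g^-(0)$ in the direction of the field are $m^*$ and $-m^*$, in some order. By continuity, if $V+h\in\mathcal S^+\cap\mathcal S^-$ is close to the origin of $\mathcal V_R$, it has states with magnetizations of both signs. Theorem 3.3 then forces $h=h_*(V)$. At $h=h_*(V)$ the same theorem provides two distinct states. This proves the assertions on the number of phases.

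Finally, let $u=V+h_*(V)$ and $u'=V'+h_*(V')$ be close to the origin of $\mathcal V_R$. For both signs,
$$
g^s(u)(u'-u)\le\psi(u')-\psi(u)\le g^s(u')(u'-u).
$$
Since $g^\pm$ are continuous and $h_*$ is Lipschitz, it follows that
$$
\big(g^+(u)-g^-(u)\big)(u'-u)=o(\|V'-V\|)\qquad\text{as }V'\to V.
$$
This is (3.2), and its right-hand side is continuous in $V$. $\square$

## References

[1] K. S. Alexander. On weak mixing in lattice models. *Probab. Theory Related Fields*, 110:441–471, 1998.

[2] M. Biskup, L. Chayes, and S. A. Kivelson. On the absence of ferromagnetism in typical 2D ferromagnets. *Comm. Math. Phys.*, 274:217–231, 2007.

[3] T. Bodineau. Slab percolation for the Ising model. *Probab. Theory Related Fields*, 132:83–118, 2005.

[4] C. Bordenave, Y. Gousseau, and F. Roueff. The dead leaves model: a general tessellation modeling occlusion. *Adv. in Appl. Probab.*, 38:31–46, 2006.

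[5] C. Borgs and J. Z. Imbrie. A unified approach to phase diagrams in field theory and statistical mechanics. *Comm. Math. Phys.*, 123:305–328, 1989.

[6] F. R. K. Chung, R. L. Graham, P. Frankl, and J. B. Shearer. Some intersection theorems for ordered sets and graphs. *J. Combin. Theory Ser. A*, 43:23–37, 1986.

[7] O. Couronné and R. J. Messikh. Surface order large deviations for 2D FK-percolation and Potts models. *Stochastic Process. Appl.*, 113:81–99, 2004.

[8] L. D'Alimonte and L. Gassmann. Uniform analyticity of local observables in FK-percolation and analyticity of the Ising spontaneous magnetisation. arXiv:2604.18558, 2026.

[9] H. A. M. Daniëls and A. C. D. van Enter. Differentiability properties of the pressure in lattice systems. *Comm. Math. Phys.*, 71:65–76, 1980.

[10] H. Duminil-Copin, S. Goswami, and A. Raoufi. Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature. *Comm. Math. Phys.*, 374:891–921, 2020.

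[11] A. C. D. van Enter. A note on the stability of phase diagrams in lattice systems. *Comm. Math. Phys.*, 79:25–32, 1981.

[12] A. C. D. van Enter, R. Fernández, and A. D. Sokal. Regularity properties and pathologies of position-space renormalization-group transformations: scope and limitations of Gibbsian theory. *J. Statist. Phys.*, 72:879–1167, 1993.

[13] H.-O. Georgii. *Gibbs Measures and Phase Transitions*. De Gruyter, second edition, 2011.

[14] J. Ginibre, A. Grossmann, and D. Ruelle. Condensation of lattice gases. *Comm. Math. Phys.*, 3:187–193, 1966.

[15] A. Giuliani, R. L. Greenbl, and V. Mastropietro. The scaling limit of the energy correlations in non-integrable Ising models. *J. Math. Phys.*, 53:095214, 2012.

[16] M. Harel and Y. Spinka. Finitary codings for the random-cluster model and other infinite-range monotone models. *Electron. J. Probab.*, 27, 2022.

[17] M. A. Katsoulakis, P. Plecháč, L. Rey-Bellet, and D. K. Tsagkarogiannis. Coarse-graining schemes for stochastic lattice systems with short and long-range interactions. arXiv preprint, 2010.

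[18] R. Kotecký and D. Preiss. Cluster expansion for abstract polymer models. *Comm. Math. Phys.*, 103:491–498, 1986.

[19] F. Martinelli and E. Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region. I. The attractive case. *Comm. Math. Phys.*, 161:447–486, 1994.

[20] R. Kotecký and S. B. Shlosman. First-order phase transitions in large entropy lattice models. *Comm. Math. Phys.*, 83:493–515, 1982.

[21] OpenAI. Conformal universality of bulk Ising correlations under weak interactions. Preprint, github.com/openai/math, 2026.

[22] S. Ott. Weak mixing and analyticity of the pressure in the Ising model. *Comm. Math. Phys.*, 377:675–696, 2020.

[23] S. Ott. Weak mixing and analyticity in random cluster and low temperature Ising models. arXiv:2003.05879, 2020.

[24] Y. M. Park. Extension of Pirogov–Sinai theory of phase transitions to infinite range interactions. I, II. *Comm. Math. Phys.*, 114:187–241, 1988.

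[25] S. A. Pirogov and Ya. G. Sinai. Phase diagrams of classical lattice systems. *Theoret. and Math. Phys.*, 25:1185–1192, 1975.

[26] A. Pisztora. Surface order large deviations for Ising, Potts and percolation models. *Probab. Theory Related Fields*, 104:427–466, 1996.

[27] R. T. Rockafellar. *Convex Analysis*. Princeton University Press, 1970.

[28] D. Ruelle. A heuristic theory of phase transitions. *Comm. Math. Phys.*, 53:195–208, 1977.

[29] A. D. Sokal. More surprises in the general theory of lattice systems. *Comm. Math. Phys.*, 86:327–336, 1982.

[30] Á. Timár. Boundary-connectivity via graph theory. *Proc. Amer. Math. Soc.*, 141:475–480, 2013.

[31] M. Zahradník. An alternate version of Pirogov–Sinai theory. *Comm. Math. Phys.*, 93:559–581, 1984.
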